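\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{titlesec}
\numberwithin{equation}{section}
\titleformat{\section}{\normalfont\normalsize\centering}{\thesection.}{0.5em}{}
\titleformat{\subsection}[runin]{\normalfont\normalsize\bfseries}{\thesubsection}{0.5em}{}[.]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\Av}{\mathcal A}
\newcommand{\F}{\mathbb F_q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nf}{\mathfrak N}
\newcommand{\sM}{\mathsf M}
\newcommand{\sE}{\mathsf E}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
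\begin{center}
{\Large\bfseries ONE-LEVEL DENSITY OF ZEROS OF $\Gamma_1(q)$\\[3pt]
$L$-FUNCTIONS BEYOND SUPPORT $3$}

\bigskip
\begin{minipage}{0.8\textwidth}\small
\textbf{ABSTRACT.} We prove the Katz--Sarnak prediction for the one-level density of $\Gamma_1(q)$ $L$-functions of prime level $q$ when the Fourier transform of the test function is supported in $(-\frac{31}{10},\frac{31}{10})$. The proof uses no unproved hypothesis and no average over $q$. Paul had obtained the range $(-\frac83,\frac83)$ under GRH. The main ingredient is a bound for the Fourier transform on $\F^2$ between two unions of lines with small integer coefficients. As an application, GRH implies that at least $67.7\%$ of the central values in the family are nonzero.
\end{minipage}
\end{center}

\section{INTRODUCTION}

\subsection{Background and main result}
The density conjecture of Katz and Sarnak \cite{KS} describes the zeros near $s=\frac12$ in a family of $L$-functions in terms of a classical compact group. It is tested against even Schwartz functions $\varphi$, and progress is measured by the admissible support of $\widehat\varphi(u)=\int\varphi(x)e(-ux)\,dx$.

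For holomorphic newforms on $\Gamma_0(q)$, Iwaniec, Luo and Sarnak \cite{ILS} reached $(-2,2)$ under GRH; see \cite{DFS} for unconditional results. For Dirichlet characters of prime modulus, Hughes and Rudnick \cite{HR} obtained $[-2,2]$. Wider ranges have mostly come from an additional average over the conductor. In this way Drappeau, Pratt and Radziwi\l\l\ \cite{DPR} reached $2+\frac{50}{1093}$ for Dirichlet characters unconditionally. Under GRH, Baluyot, Chandee and Li \cite{BCL} reached $4$ for newforms, and Chandee, Li and Milinovich \cite{CLM} reached $3$ for newforms of a given sign.

The cusp forms on $\Gamma_1(q)$ form a unitary family with about $q^2$ members at the single conductor $q$. Its orthogonality properties were studied by Iwaniec and Li \cite{IL}. Paul \cite{Paul} proved the density conjecture for this family with support in $(-\frac83,\frac83)$, assuming GRH. We remove the hypothesis and extend the range past $3$.

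Fix an odd integer $k\ge3$ and let $q$ be a large prime. For an odd character $\chi$ modulo $q$, let $H_k(q,\chi)$ be the basis of $S_k(\Gamma_0(q),\chi)$ consisting of normalized newforms, and let $\lambda_f(n)$ be the normalized Hecke eigenvalues. We write the nontrivial zeros of $L(s,f)=\sum\lambda_f(n)n^{-s}$ as $\frac12+i\gamma_f$, where $\gamma_f$ may be complex. The harmonic average over the family is
\[
\Av(x_f)=\frac{2}{q-1}\sum_{\substack{\chi\bmod q\\ \chi(-1)=-1}}\ \frac{\Gamma(k-1)}{(4\pi)^{k-1}}\sum_{f\in H_k(q,\chi)}\frac{x_f}{\langle f,f\rangle}.
\]
If $\widehat\varphi$ has compact support then $\varphi$ is entire, so the following statement makes sense without GRH.

\begin{theorem}\label{main}
Let $k\ge3$ be odd, and let $\varphi$ be an even Schwartz function with $\operatorname{supp}\widehat\varphi\subset(-\frac{31}{10},\frac{31}{10})$. Then, as $q\to\infty$ through the primes,
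\[
D_{\mathcal F}(\varphi):=\Av\bigg(\sum_{\gamma_f}\varphi\Big(\frac{\gamma_f\log q}{2\pi}\Big)\bigg)=\int_{-\infty}^\infty\varphi(x)\,dx+O_{k,\varphi}\Big(\frac1{\log q}\Big).
\]
\end{theorem}

The natural goal for this family is $(-4,4)$, the range suggested by square-root cancellation in exponential sums over primes. We do not reach it, and we do not claim that $\frac{31}{10}$ is the limit of our method.

In Section \ref{S3} the theorem is deduced from Lemmas \ref{typeI} and \ref{typeII}, which are proved in Sections \ref{S4} and \ref{S5}. The second of them rests on a finite field estimate, Lemma \ref{key}, proved in Section \ref{S6}.

\subsection{Application}
Under GRH, Paul \cite{Paul} showed that a harmonic proportion of at least $\frac58$ of the central values are nonzero. Unconditionally, Zhou \cite{Zhou} has obtained $\frac12$ for $k\ge5$.

\begin{corollary}
Assume GRH for the functions $L(s,f)$ in the family. Then, as $q$ runs through the primes,
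\[
\liminf_{q\to\infty}\Av\big(\one_{L(\frac12,f)\ne0}\big)\ge\frac{21}{31}=0.677\ldots.
\]
\end{corollary}

\begin{proof}
Let $g$ be real, even, smooth and supported in $(-\frac{31}{20},\frac{31}{20})$, with $\int g=1$, and take $\varphi=\widehat g^{\,2}$. Under GRH the sum over zeros is at least $\one_{L(1/2,f)=0}$. We can make $\int\varphi=\int g^2$ arbitrarily close to $\frac{10}{31}$, and $\Av(1)\to1$ by \eqref{weil} below.
\end{proof}

\subsection{Outline of the proof}
We must find cancellation in $\sum_{n\asymp P}\Lambda(n)\Av(\lambda_f(n))$ for $P<q^{31/10}$. As in \cite{DPR}, we decompose $\Lambda$ instead of appealing to GRH. The hard case is a bilinear sum with lengths $M=qG$ and $N=qH$.

We write its Kloosterman term as an integral over $SL_2(\Z)\backslash\mathbb H$. The integrand is a bilinear form whose matrix consists of unitary $q\times q$ blocks $U_{v,w}$, indexed by about $G$ vectors $v\in\Z^2$ and about $H$ vectors $w\in\Z^2$. After a change of basis it is $\sqrt q$ times the Fourier transform on $\F^2$, restricted to the lines $\det(x,v)=1$ on one side and $\det(y,w)=1$ on the other. We need its squared norm to be smaller than $q$. The trivial bound $GH=P/q^2$ gives this for $P<q^3$.

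To save a further $q^{1/10}$, we let $v$ and $w$ run through arithmetic progressions. The lines attached to a progression pass through one point, and the corresponding blocks are diagonalized simultaneously by characters $n\mapsto\psi(n-p)$. This leaves the small matrices $\big(\overline\psi(\det(v,w))\big)$. We cannot bound these for every $\psi$, but counting points on modular hyperbolas shows that few $\psi$ are bad. As the progression varies, the centre $p$ ranges over a large part of $\F$, and no vector can concentrate on the bad characters for many centres at once.

Several of the ingredients are familiar. Averaging over short progressions goes back to Vinogradov and Burgess. The inequality \eqref{mub} is the fourth moment property of mutually unbiased bases (compare \cite{WF}). Bounding a bilinear form by the trace of a power, and thus by a count in a finite group, has been used for Kloosterman sums of a fixed modulus by Shkredov \cite{Sh} and by Blomer and Pascadi \cite{BP}.

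\section{PRELIMINARY LEMMAS}

Throughout, $\eps>0$ is arbitrarily small and may change from line to line. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm of a vector or the operator norm of a matrix. The letter $\psi$ runs over all characters modulo $q$, with $\psi(0)=0$.

\begin{lemma}\label{pet}
If $q\nmid u$, then $\Av\big(\chi(u)\overline{\lambda_f(m)}\lambda_f(n)\big)$ equals
\[
\sum_\pm\pm\Bigg(\one_{m=n}\one_{u\equiv\pm1\,(q)}+2\pi i^{-k}\sum_{\substack{r\ge1\\ q\nmid r}}\frac1{qr}\sumstar_{\substack{d\bmod qr\\ d\equiv\pm u\,(q)}}e\Big(\frac{m\bar d+nd}{qr}\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}{qr}\Big)\Bigg)+O\Big(\frac{mn}{q^5}\Big).
\]
In particular, writing $\Delta(n)=\Av(\lambda_f(n))$, we have for $n\le q^4$
\begin{equation}\label{weil}
\Delta(n)=\one_{n=1}+O(n^{1/4}q^{-3/2+\eps}),\qquad
\Av(\chi(u))=\one_{u\equiv1\,(q)}-\one_{u\equiv-1\,(q)}+O(q^{-3}).
\end{equation}
\end{lemma}

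\begin{proof}
We average Petersson's formula \cite[Chapter 14]{IK} over odd $\chi$, as in \cite{IL}. Its Kloosterman sum is $\sum^*_{d\bmod qr}\overline\chi(d)e((m\bar d+nd)/qr)$. The terms with $q\mid r$ are bounded trivially, using $J_{k-1}(x)\ll\min(1,x^2)$, and the second part of \eqref{weil} follows in the same way. For $q\nmid r$ the inner sum has modulus $|S(\bar qm,\bar qn;r)|$, so Weil's bound gives the first part.
\end{proof}

Consider a sum $\sum_{n\ll P}c_n\Delta(n)$ with $c_n\ll q^\eps$ and $P\le q^{31/10}$. The terms with $q\mid n$ and the error term of Lemma \ref{pet} together contribute
\begin{equation}\label{discard}
\ll q^\eps\big(P^{5/4}q^{-5/2}+P^2q^{-5}\big)\ll P^{1/2}q^{-1/6}.
\end{equation}

\begin{lemma}[{Cilleruelo--Garaev \cite[Theorem 1]{CG}}]\label{CG}
Let $q\nmid\lambda$. The congruence $(x+s)(y+t)\equiv\lambda\pmod q$ has $O(q^\eps)$ solutions with $x,y$ in a given interval of length at most $q^{1/4}$, uniformly in $s,t,\lambda$. If $s=t$, the length may be as large as $q^{1/3}$.
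\end{lemma}

\begin{lemma}[{Burgess; see Heath-Brown--Pierce \cite[Theorem 1.4]{HP} with $r=3$}]\label{burgess}
If $\psi$ is nonprincipal, $\vartheta\in\mathbb R$, and $I$ is an interval of length $L<q^{5/8}$, then
$\sum_{n\in I}\psi(n)e(n\vartheta)\ll L^{2/3}q^{1/8+\eps}$.
\end{lemma}

The explicit formula does not require GRH.

\begin{lemma}[{see \cite[Theorem 5.12]{IK}}]\label{explicit}
Let $\varphi$ be a real even Schwartz function with $\widehat\varphi$ compactly supported. For $f\in H_k(q,\chi)$,
\[
\sum_{\gamma_f}\varphi\Big(\frac{\gamma_f\log q}{2\pi}\Big)=\widehat\varphi(0)-\frac2{\log q}\Re\sum_n\frac{\Lambda_f(n)}{\sqrt n}\widehat\varphi\Big(\frac{\log n}{\log q}\Big)+O\Big(\frac1{\log q}\Big).
\]
Here $\Lambda_f$ is supported on prime powers, and $\Lambda_f(p^l)=\big(\lambda_f(p^l)-\one_{l\ge2}\,\chi(p)\lambda_f(p^{l-2})\big)\log p$.
\end{lemma}

\section{PROOF OF THEOREM \ref{main}}\label{S3}

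\subsection{Initial setup}
We may assume that $\varphi$ is real. Fix $\theta<\frac{31}{10}$ with $\operatorname{supp}\widehat\varphi\subset(-\theta,\theta)$, and average Lemma \ref{explicit} over the family. In the sum over $n$, the terms $\chi(p)\lambda_f(p^{l-2})$ contribute $O(1)$, by Deligne's bound for $l\ge3$ and by \eqref{weil} for $l=2$. After a smooth dyadic partition it therefore suffices to find $\delta>0$ such that
\begin{equation}\label{goal}
\sum_n\Lambda(n)\Delta(n)W(n/P)\ll P^{1/2}q^{-\delta}.
\end{equation}
Here $W$ is smooth and supported in $[\frac12,2]$, with $W^{(j)}\ll_j1$, and $P$ is smaller than $q^\theta$ by a fixed power of $q$. For $P\le q$ this follows from \eqref{weil}. For larger $P$ we use the next two lemmas, in which $|\alpha_m|,|\beta_n|\le1$ and $M,N\ge1$.

\begin{lemma}\label{typeI}
Let $MN\le q^{31/10}$ and $N\ge q^{9/10}$. Let $V$ be smooth and supported in $[\frac12,2]$, with $|V|,|V'|,|V''|\le1$. Then
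\[
\sum_{m\le M}\sum_n\alpha_mV(n/N)\Delta(mn)\ll(MN)^{1/2}q^{-1/20}.
\]
\end{lemma}

\begin{lemma}\label{typeII}
For each $\theta<\frac{31}{10}$ there is $\delta>0$ such that, if $MN\le q^\theta$ and $M,N\le q^{15/8}$, then
\[
\sum_{m\le M}\sum_{n\le N}\alpha_m\beta_n\Delta(mn)\ll(MN)^{1/2}q^{-\delta}+q^\eps.
\]
\end{lemma}

\subsection{Proof of Theorem \ref{main}}
Let $P>q$. Heath-Brown's identity \cite[Proposition 13.3]{IK} expresses $\Lambda(n)$, for $n\le2P$, through convolutions of at most eight factors. Each factor is $1$, $\log$, or the M\"obius function restricted to $[1,(2P)^{1/4}]$. We localize the variables smoothly at dyadic sizes $q^{\nu_i}$, where $\nu_i\ge0$ and $\prod q^{\nu_i}\asymp P$, and separate them in $W$ by Mellin inversion. The resulting twists $n^{it}$ are harmless, because the Mellin transform of $W$ decays rapidly.

If some $\nu_i\ge\frac9{10}$, that factor is $1$ or $\log$, and Lemma \ref{typeI} gives \eqref{goal}.

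Otherwise, divide the $\nu_i$ into two classes with sums $S\ge S'$, with $S$ as small as possible. We claim that $S\le\frac{93}{50}$. If not, then $S'<\frac{62}{50}$, and by minimality each nonzero $\nu_i$ in the first class is at least $S-S'>\frac{31}{50}$. There are at least two of them, and any two have a sum in $(\frac{62}{50},\frac95)$. Taking these two as one class gives a better division, a contradiction. Since $\frac{93}{50}<\frac{15}8$, Lemma \ref{typeII} gives \eqref{goal}. \qed

\section{PROOF OF LEMMA \ref{typeI} -- THE TYPE I SUMS}\label{S4}

By \eqref{discard} we may assume $q\nmid m$ and replace $\Delta(mn)$ by the Kloosterman terms of Lemma \ref{pet}. The two signs give conjugate exponential sums, so we treat $d\equiv1\pmod q$. Put
\[
R_0=\sqrt{MN}/q,\qquad L=1+M/q=1+qR_0^2/N,
\]
and consider a dyadic range $R\le r<2R$. We use
\[
J_{k-1}(2x)=\frac1{2\pi i}\int_{(\sigma)}\frac{\Gamma(\frac{k-1}2-s)}{\Gamma(\frac{k+1}2+s)}\,x^{2s}\,ds,
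\]
with $\sigma=\frac14+\eps$ if $R\le R_0$ and $\sigma=\frac78$ otherwise. The gamma quotient is $\ll|s|^{-1-2\sigma}$. By Poisson summation,
\[
\sum_nV\Big(\frac nN\Big)\Big(\frac nN\Big)^se\Big(\frac{mnd}{qr}\Big)=N\sum_{j\equiv md\,(qr)}V_s\Big(\frac{jN}{qr}\Big),\qquad V_s(\xi)=\int V(x)x^se(\xi x)\,dx.
\]
Here $j\ne0$ because $q\nmid m$. The second derivative test and integration by parts give $V_s(\xi)\ll|s|^{-1/2}(1+|\xi|/|s|)^{-2}$, so that
\begin{equation}\label{Vs}
\sum_{j\ne0}\ \max_{R\le r<2R}\Big|V_s\Big(\frac{jN}{qr}\Big)\Big|\ll|s|^{1/2}\,\frac{qR}N.
\end{equation}

Write $\bar d=1+qy$. The condition $j\equiv md\pmod{qr}$ says that $m=j+ql$ with $jy\equiv l\pmod r$. Hence the sum over $d$ of $e(\bar d/qr)$ becomes $e(1/qr)f_r(l)$, where
\[
f_r(l)=\sum_{\substack{y\bmod r,\ (1+qy,r)=1\\ jy\equiv l\,(r)}}e\Big(\frac yr\Big)=\sum_{x\bmod r}\widehat f_r(x)e\Big(\frac{xl}r\Big).
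\]
Up to a unimodular factor, $r\widehat f_r(x)$ is the Ramanujan sum modulo $r$ at $1-xj$. Thus $|\widehat f_r(x)|\le(1-xj,r)/r$. If $(x,r)=g$, then $(1-xj,r)$ is coprime to $g$ and so divides $r/g$. Therefore
\[
\sum_{(x,r)=g}|\widehat f_r(x)|^2\le\frac1{r^2}\sum_{t\mid r/g}t^2\cdot\frac r{gt}\ll\frac{r^\eps}{g^2}.
\]
For fixed $g$ the fractions $x/r$ are distinct modulo $1$ and $\gg R^{-2}$ apart. For fixed $j$ the variable $l$ lies in an interval of length $L$. We apply the additive large sieve for each $g$, then sum over $g$ and use Cauchy--Schwarz. For any $|c_r|\le1$ this gives
\[
\sum_l\bigg|\sum_{\substack{R\le r<2R\\ q\nmid r}}c_rf_r(l)\bigg|\ll L^{1/2}(L+R^2)^{1/2}R^{1/2+\eps}.
\]
By \eqref{Vs} the integral over $s$ converges, and the dyadic range contributes at most a constant times $(R_0/R)^{2\sigma}L^{1/2}(L+R^2)^{1/2}R^{1/2+\eps}$. The sum over $R$ is
\[
\ll q^\eps\big(LR_0^{1/2}+L^{1/2}R_0^{3/2}\big)\ll q^\eps(MN)^{1/2}\bigg(\frac{R_0^{3/2}}N+\frac{R_0^{3/2}}{\sqrt{qN}}+\frac{R_0^{1/2}+R_0^{-1/2}}q\bigg).
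\]
Since $q^{-11/20}\le R_0\le q^{11/20}$ and $N\ge q^{9/10}$, the last bracket is $\ll q^{-3/40}$. \qed

\section{PROOF OF LEMMA \ref{typeII} -- THE TYPE II SUMS}\label{S5}

\subsection{A bilinear form over $\F$}
Write $v\wedge w=v_1w_2-v_2w_1$, and let $\ee$ be a nontrivial additive character of $\F$. For each $v\in\Z^2$ that is nonzero modulo $q$, choose $v^*\in\F^2$ with $v^*\wedge v=1$. For $m,n\in\F$ put
\begin{equation}\label{U}
U_{v,w}(m,n)=\frac1{\sqrt q}\,\ee\bigg(\frac{1+mn-(v^*\wedge w)m-(w^*\wedge v)n}{v\wedge w}\bigg)
\end{equation}
if $q\nmid v\wedge w$, and $U_{v,w}=0$ otherwise. In the first case $U_{v,w}$ is a unitary matrix. If $\gamma_v$ denotes the matrix with rows $v^*,v$, then
\begin{equation}\label{gamma}
\gamma_v\gamma_w^{-1}=\begin{pmatrix}v^*\wedge w&-v^*\wedge w^*\\ v\wedge w&w^*\wedge v\end{pmatrix}.
\end{equation}
This has determinant $1$, so \eqref{U} can also be written as
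\begin{equation}\label{U2}
U_{v,w}(m,n)=\frac{\ee(v^*\wedge w^*)}{\sqrt q}\,\ee\bigg(\frac{(m-w^*\wedge v)(n-v^*\wedge w)}{v\wedge w}\bigg).
\end{equation}

Given functions $a_v,b_w$ on $\F$, indexed by finite sets $\mathcal V,\mathcal W$, let
\[
\mathcal B=\sum_{v\in\mathcal V}\sum_{w\in\mathcal W}\sum_{m,n\in\F}a_v(m)b_w(n)U_{v,w}(m,n).
\]
We write $|\mathcal B|^2=\Nf\,\|a\|^2\|b\|^2$, where $\|a\|^2=\sum_v\|a_v\|^2$ and similarly for $b$. The \emph{trivial bound} is $\Nf\le|\mathcal V||\mathcal W|$. Replacing $v^*$ by $v^*+sv$ multiplies \eqref{U} by $\ee(-sm)$, which can be absorbed in $a_v$. The same holds for $w^*$. So we are free to choose $v^*$ and $w^*$ when proving the following lemma.

\begin{lemma}\label{key}
Let $\tau\ge1$ and $A\ge D\ge1$. Put
\[
C=D\tau,\qquad G=A^2\tau,\qquad H=D^2\tau,\qquad T=GHq^{-11/10},
\]
and assume $G\ll q$. Let $\mathcal V$ consist of integer vectors with $1\le|v_1|\le A$ and $|v_2|\le A\tau$. Let $\mathcal W$ consist of primitive vectors with $1\le|w_1|\le D$, $|w_2|\le C$ and $\max(|w_1|/D,|w_2|/C)\gg1$. Suppose that
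\begin{equation}\label{vanish}
a_v(v_1/w_1)=b_w(w_1/v_1)=0\qquad(v\in\mathcal V,\ w\in\mathcal W).
\end{equation}
Then, uniformly in $\ee$,
\[
\Nf\ll q^\eps\big(G\sqrt H+qT^{1/4}+qT^2\big).
\]
\end{lemma}

\subsection{Unfolding the Kloosterman term}
By \eqref{discard} we may assume that $\alpha$ and $\beta$ are supported on integers coprime to $q$. We apply the Hecke relations
\[
\lambda_f(mn)=\sum_{u\mid(m,n)}\mu(u)\chi(u)\lambda_f(m/u)\lambda_f(n/u),\qquad\lambda_f(m)=\chi(m)\overline{\lambda_f(m)}.
\]
We rename $m/u,n/u$ as $m,n$ and use Lemma \ref{pet} with $um$ in place of $u$. The error term is bounded as in \eqref{discard}. The diagonal terms have $m=n$, $um\le\sqrt{MN}$ and $um\equiv\pm1\pmod q$, so they contribute $\ll q^\eps(1+\sqrt{MN}/q)$.

By the Chinese remainder theorem and the relation $\bar q/r+\bar r/q\equiv1/(qr)\pmod1$, the Kloosterman terms equal
\[
K_u(m,n)=\frac1q\sum_{\substack{r\in\Z\\ q\nmid r}}\ \sum_{\substack{a,d\bmod r\\ ad\equiv1}}e\Big(\frac{\bar r(\bar u+umn-am-dn)}q\Big)\,\frac{2\pi i^{-k}}r\,e\Big(\frac{am+dn}{qr}\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}{q|r|}\Big),
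\]
where the negative $r$ account for the minus sign. We shall prove that, under the hypotheses of Lemma \ref{typeII} and uniformly in $u$,
\begin{equation}\label{Kgoal}
\sum_{m\le M}\sum_{n\le N}\alpha_m\beta_nK_u(m,n)\ll(MN)^{1/2}q^{-\delta}.
\end{equation}
Applying this with lengths $M/u$, $N/u$ and summing over $u$ gives the lemma.

For $\gamma=\left(\begin{smallmatrix}a&*\\ r&d\end{smallmatrix}\right)\in SL_2(\Z)$ and $z=x+iy\in\mathbb H$ put
\[
F_m(\gamma,z)=(m/q)^{(k-1)/2}\,y^{k/2}(rz+d)^{-k}e(m\gamma z/q).
\]
The integral that gives the Fourier coefficients of Poincar\'e series \cite[Section 3.2]{Iw} is valid for all positive real frequencies. For $r>0$ it gives
\[
\int_{\mathbb H}F_m(\gamma,z)\overline{F_n(I,z)}\,\frac{dx\,dy}{y^2}=c_k\,\frac{2\pi i^{-k}}r\,e\Big(\frac{am+dn}{qr}\Big)J_{k-1}\Big(\frac{4\pi\sqrt{mn}}{q|r|}\Big),\qquad c_k=\frac{\Gamma(k-1)}{(4\pi)^{k-1}}.
\]
This also holds for $r<0$, since both sides are odd in $\gamma$.

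Take $\ee(x)=e(\bar ux/q)$. For primitive $v$ choose $v^*\in\Z^2$ with $\gamma_v\in SL_2(\Z)$, and let $\mathcal D$ be the standard fundamental domain. Then
\begin{equation}\label{unfold}
K_u(m,n)=\frac1{2c_k\sqrt q}\int_{\mathcal D}\ \sum_{v,w\ \mathrm{primitive}}U_{v,w}(um,un)F_m(\gamma_v,z)\overline{F_n(\gamma_w,z)}\,\frac{dx\,dy}{y^2}.
\end{equation}
To see this, note that the summand does not depend on the choice of $v^*$ and $w^*$. By \eqref{gamma} it is a function of $\gamma=\gamma_v\gamma_w^{-1}$ and $\gamma_wz$. The sum over $w$ unfolds $\mathcal D$ to two copies of the strip $0\le x<1$. The right translates of $\gamma$ by $\left(\begin{smallmatrix}1&\Z\\0&1\end{smallmatrix}\right)$ then unfold the strip to $\mathbb H$. Everything converges absolutely because $k\ge3$.

By \eqref{unfold}, the left side of \eqref{Kgoal} is $(2c_k\sqrt q)^{-1}$ times the integral over $\mathcal D$ of a form $\mathcal B$, with
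\[
a_v(\xi)=\sum_{um\equiv\xi\,(q)}\alpha_mF_m(\gamma_v,z),\qquad b_w(\xi)=\sum_{un\equiv\xi\,(q)}\beta_n\overline{F_n(\gamma_w,z)}.
\]

\subsection{Proof of \eqref{Kgoal}}
For $z\in\mathcal D$ put $\tau=2y\ge1$, so that
\[
1/\Im(\gamma_vz)\asymp v_1^2\tau+v_2^2/\tau.
\]
For $G=1,2,4,\dots$ let $\mathcal V_z(G)$ be the set of primitive $v$ with $G/2<1/\Im(\gamma_vz)\le G$, the lower bound being omitted when $G=1$. It has $O(G)$ elements. Put $G_0=\max(1,M/q)$ and $H_0=\max(1,N/q)$. Unfolding and Parseval's identity give
\[
\int_{\mathcal D}\sum_{v\in\mathcal V_z(G)}\|a_v\|^2\,\frac{dx\,dy}{y^2}=2\sum_m|\alpha_m|^2\int\Big(\frac{my}q\Big)^{k-1}e^{-4\pi my/q}\,\frac{dy}y\ll\|\alpha\|^2\min\Big(1,\frac{G_0}G\Big)^2,
\]
where $1/y$ runs over the range defining $\mathcal V_z(G)$. The analogous bound holds for $b$. Hence, if $\Nf\le\Nf_0$ on the block $\mathcal V_z(G)\times\mathcal V_z(H)$ for every $z$, this block contributes
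\begin{equation}\label{block}
\ll\|\alpha\|\|\beta\|\,\omega\,(\Nf_0/q)^{1/2},\qquad\omega=\min(1,G_0/G)\min(1,H_0/H).
\end{equation}
Note that $\omega G^sH^t\le G_0^sH_0^t$ for $0\le s,t\le1$.

If $\min(M,N)<q$, then $G_0H_0\le q^{7/8}$, and the trivial bound $\Nf\ll GH$ proves \eqref{Kgoal}. So let $M,N\ge q$. Then
\[
G_0H_0\le q^{\theta-2},\qquad G_0\sqrt{H_0}\le q^{79/80},\qquad H_0\sqrt{G_0}\le q^{79/80}.
\]
By the trivial bound, the blocks with $G>q$ contribute $\ll(MN)^{1/2}G_0\sqrt{H_0}/q$ in total, which is acceptable. Those with $H>q$ are similar. There remain $O(\log^2q)$ blocks, and by symmetry we may assume $H\le G\le q$.

The vectors $\pm(0,1)$, on either side, are handled by the trivial bound $\Nf\ll G$. The other vectors satisfy the size conditions of Lemma \ref{key}, after $G$ and $H$ are multiplied by an absolute constant. To arrange \eqref{vanish}, let $\mathcal E$ be the set of residues $i/j$ with $q\nmid ij$ and $|ij|\le K\sqrt{GH}$, for a large constant $K$. This set is independent of $z$, contains every $v_1/w_1$ and $w_1/v_1$, and has $\ll q^\eps\sqrt{GH}$ elements. The part of $\alpha$ with $um\in\mathcal E$ has squared norm $\ll M|\mathcal E|/q$, and similarly for $\beta$. By \eqref{block} and the trivial bound, these parts contribute
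\[
\ll(MN)^{1/2}\omega\,(GH)^{3/4}q^{-1+\eps}\ll(MN)^{1/2}q^{-1/6}.
\]
Once they are removed, Lemma \ref{key} and \eqref{block} bound the block by
\[
(MN)^{1/2}q^\eps\big(q^{-1/80}+q^{(\theta-31/10)/4}\big)^{1/2}.
\]
This proves \eqref{Kgoal}, and with it Lemma \ref{typeII}. \qed

\section{PROOF OF LEMMA \ref{key} -- THE FINITE FIELD ESTIMATE}\label{S6}

Put $R=\sqrt{GH}=AC$, so that $R^2=q^{11/10}T$. The trivial bound $\Nf\ll R^2$ suffices unless
\[
q^{-2/15}\le T\le q^{1/10},\qquad\text{that is,}\qquad q^{29/60}\le R\le q^{3/5},
\]
which we now assume. We shall often use $G\ge R$ and $GC^2\ge R^2$. There are four cases, and in the first three we fix a parameter $Y$:
\[
\begin{array}{lll}
\text{Case 1:}&C\le q^{1/5},&Y=\lfloor\min(q^{1/5},q^{3/10}/C)\rfloor;\\[2pt]
\text{Case 2:}&q^{1/5}<C\le q^{3/10},&Y=\lfloor q^{1/10}\rfloor;\\[2pt]
\text{Case 3:}&C>q^{3/10}\text{ and }A\ge q^{1/10},\quad&Y=\lfloor q^{1/10}\rfloor;\\[2pt]
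\text{Case 4:}&A<q^{1/10}.&
\end{array}
\]
In Cases 1--3 we have $q^{1/10}\ll Y\le A$.

\subsection{Reduction to moments in Cases 1--3}
Fix $d$ with $1\le|d|\le D$ and consider the vectors $w=(d,c)$ with $|c|\le C$. We put $b_w=0$ if $w\notin\mathcal W$, and take $w^*=(0,-1/d)$ for all of them. By \eqref{vanish} and Cauchy--Schwarz, their contribution to $\mathcal B$ is at most $\|a\|\big(\sum_{v\in\mathcal V}Q(v)\big)^{1/2}$, where
\[
Q(v)=\sum_{m\ne v_1/d}\bigg|\sum_c\sum_nU_{v,(d,c)}(m,n)b_{(d,c)}(n)\bigg|^2.
\]
The quantity $Q(v)$ does not depend on $v^*$.

We cover $\mathcal V$ by progressions. Let $\mathcal H_d$ be the set of primitive vectors $h$ with
\[
1\le h_1\le A/Y,\qquad(h_1,d)=1,\qquad X<h_2\le2X.
\]
Here $X=A\tau/Y$ if $A/(YD)$ is below a small constant, and $X=\max(A\tau/Y,C)$ otherwise. In both cases $X\asymp A\tau/Y$ and no $\pm h$ lies in $\mathcal W$. Also $q^{-\eps}G/Y^2\ll|\mathcal H_d|\ll G/Y^2$, and $G/Y^2\ge q^{1/12}$.

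Let $\mathcal P_d$ be the set of pairs $\pi=(v,h)$ with $h\in\mathcal H_d$, $|v_1|\le2A$, $|v_2|\le3YX$ and $h\wedge v\ne0$. Since $h\wedge v\ll G/Y$, we have $q\nmid h\wedge v$. Moreover $|\mathcal P_d|\asymp G|\mathcal H_d|$, and each element of $\mathcal V$ has at least $Y(|\mathcal H_d|-1)$ representations $v+ih$ with $\pi\in\mathcal P_d$ and $1\le i\le Y$. Hence
\begin{equation}\label{cover}
\sum_{v\in\mathcal V}Q(v)\ll\frac GY\cdot\frac1{|\mathcal P_d|}\sum_{\pi\in\mathcal P_d}\ \sum_{i\le Y}Q(v+ih).
\end{equation}

For a given $\pi$ we may take $(v+ih)^*=h/(h\wedge v)$ for every $i$. Put
\[
p_w(\pi)=\frac{h\wedge w}{h\wedge v}\in\F,\qquad r(i,c)=(v+ih)\wedge(d,c),\qquad\sM=\big(\overline\psi(r(i,c))\big)_{i\le Y,\ |c|\le C},
\]
and
\[
B_w(t)=\frac1{\sqrt q}\sum_nb_w(n)\ee(tn),\qquad\widehat b_w(p,\psi)=\frac1{\sqrt{q-1}}\sum_{t\ne0}B_w(t)\ee(-pt)\overline\psi(t).
\]
Let $s=m-(v_1+ih_1)/d\ne0$. By \eqref{U2}, the sum over $n$ in $Q(v+ih)$ equals
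\[
\frac1{\sqrt{q-1}}\sum_\psi\widehat b_w(p_w(\pi),\psi)\,\psi(s)\,\overline\psi(r(i,c)),
\]
up to a unimodular factor depending only on $\pi$ and $d$. Orthogonality in $s$ gives
\begin{equation}\label{diag}
\sum_{i\le Y}Q(v+ih)\le\sum_\psi\|\sM\|^2\sum_{w=(d,c)}|\widehat b_w(p_w(\pi),\psi)|^2.
\end{equation}

Let $\E_\psi$ denote the average over $\psi$, and $\E_d$ the average over $\pi\in\mathcal P_d$ and $\psi$.

\begin{lemma}\label{moments}
For $\Theta\ge0$ and $\nu\in\{3,4\}$,
\[
\Nf\ll q^\eps\,\frac GY\sum_{1\le|d|\le D}\Big(\Theta+\big(\Phi\,\E_d(\|\sM\|^2-\Theta)_+^\nu\big)^{1/\nu}\Big),\qquad\Phi=1+\frac{YR}G+\frac{qY^2}{GR}+\frac{qY^3}{G^2}.
\]
\end{lemma}

\begin{proof}
Fix $w=(d,c)\in\mathcal W$, and let $\varrho(p)$ be the proportion of $\pi\in\mathcal P_d$ with $p_w(\pi)=p$. We first show that
\begin{equation}\label{spread}
q\sum_p\varrho(p)^2\ll q^\eps\Phi.
\end{equation}
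We must count the solutions of $(h\wedge w)(h'\wedge v')\equiv(h'\wedge w)(h\wedge v)\pmod q$. All four factors are nonzero integers, and $h\wedge w,\ h'\wedge w\ll R/Y$. There are $\ll G^2/Y^3$ choices for $h$ and the number $h'\wedge v'$. By the divisor bound there are then $\ll q^\eps(1+GR/(qY^2))$ choices for the numbers $h'\wedge w$ and $h\wedge v$. The vector $h'$ is now determined up to multiples of $w$. By the lower bound on $w$, this leaves $\ll1+A/(YD)=1+G/(YR)$ choices. Finally $v$ and $v'$ are determined up to multiples of $h$ and $h'$, which leaves $O(Y^2)$ choices. Dividing by $|\mathcal P_d|^2\gg q^{-\eps}G^4/Y^4$ gives \eqref{spread}.

The equations $t_1+t_2=t_3+t_4$ and $t_1t_2=t_3t_4$ in $\F$ force $\{t_1,t_2\}=\{t_3,t_4\}$. Therefore
\begin{equation}\label{mub}
\sum_{p\in\F}\sum_\psi|\widehat b_w(p,\psi)|^4\le\frac{2q}{q-1}\|b_w\|^4.
\end{equation}
For $b_w\ne0$ put $g(p,\psi)=(q-1)|\widehat b_w(p,\psi)|^2/\|b_w\|^2$. Then $\E_\psi g\le1$ for each $p$, and $\sum_p\E_\psi g^2\le2q$. Evaluating $g$ at $p=p_w(\pi)$ and using Cauchy--Schwarz twice, we get
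\[
\E_d\,g^{3/2}\le\sum_p\varrho(p)\big(\E_\psi g^2\big)^{1/2}\ll q^\eps\Phi^{1/2}.
\]
Let $f=(\|\sM\|^2-\Theta)_+$. Two applications of H\"older's inequality give
\[
\E_d\,gf\le\big(\E_d\,gf^{\nu/3}\big)^{3/\nu}\le\big(\E_d\,g^{3/2}\big)^{2/\nu}\big(\E_df^\nu\big)^{1/\nu}\ll q^\eps\big(\Phi\,\E_df^\nu\big)^{1/\nu}.
\]
We insert $\|\sM\|^2\le\Theta+f$ in \eqref{diag} and \eqref{cover}, and sum over $d$ by Cauchy--Schwarz.
\end{proof}

In particular, suppose that $\E_d(\|\sM\|^2-\Theta)_+^\nu\ll q^\eps(YC)^\nu\rho$ for every $d$, or only on average over $d$ with weight $|d|$. By H\"older's inequality in $d$, and since $GCD=R^2$,
\begin{equation}\label{master}
\Nf\ll q^\eps R^2\Big(\frac\Theta{YC}+(\Phi\rho)^{1/\nu}\Big).
\end{equation}

To estimate the moments, let $C'\asymp C$ be the number of columns of $\sM$, and let $\sE$ be the off-diagonal part of $\sM\sM^*$. The eigenvalues of $\sE$ are at least $-C'$, and the largest is at least $\|\sM\|^2-C'$. We also have
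\begin{equation}\label{minor}
r(i,c)r(i',c')-r(i,c')r(i',c)=(i'-i)(c'-c)\,d\,(v\wedge h).
\end{equation}
So the polynomials $c\mapsto r(i,c)$, of degree at most one, are pairwise linearly independent modulo $q$. The same is true of the polynomials $i\mapsto r(i,c)$.

\subsection{Bound in Case 1}
By \eqref{minor}, $r(i,c)/r(i',c)$ is an injective function of $c$ when $i\ne i'$. Hence $\E_\psi\operatorname{tr}\sE^2\ll Y^2C$. Next, $\E_\psi\operatorname{tr}\sE^3$ is the sum, over triples $\ell_1,\ell_2,\ell_3$ of distinct polynomials $r(i,\cdot)$, of the number of solutions of
\[
\ell_1(c_1)\ell_2(c_2)\ell_3(c_3)\equiv\ell_2(c_1)\ell_3(c_2)\ell_1(c_3)\not\equiv0\pmod q.
\]
Let $\sigma_j$ be the slope of $\ell_j$. At most one slope vanishes modulo $q$, so after a cyclic permutation $\sigma_2\not\equiv0$. For fixed $c_3$ the congruence describes the graph of an invertible M\"obius transformation. The coefficient of $c_1c_2$ is $\sigma_2(\sigma_1\ell_3-\sigma_3\ell_1)(c_3)$, and $\sigma_1\ell_3-\sigma_3\ell_1$ is a nonzero constant. So the congruence has the form considered in Lemma \ref{CG}, and $\E_\psi\operatorname{tr}\sE^3\ll q^\eps Y^3C$. Thus
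\[
\E_\psi(\|\sM\|^2-C')_+^3\le\E_\psi\operatorname{tr}\big(\sE^2(\sE+C'I)\big)\ll q^\eps(Y^3C+Y^2C^2).
\]
If $Y>C$ we argue with the transpose of $\sM$ instead, which is allowed because $Y\le q^{1/5}$. In either case \eqref{master} holds with $\nu=3$, $\Theta=Y+C'$ and $\rho=1/(YC)$.

From $Y\le q^{3/10}/C$, $G\ge R^2/C^2$ and $C\le q^{1/5}$ we obtain
\[
\Phi\le1+\frac{q^{1/2}}R+\frac{q^{8/5}}{R^3}+\frac{q^{21/10}}{R^4}\ll1+T^{-3/2}.
\]
Also $\rho\ll q^{-3/10}+q^{-1/5}/C$, so $(\Phi\rho)^{1/3}\ll1/C+q^{-1/10}\Phi^{1/2}$. Since $R^2/C=GD\le G\sqrt H$, we conclude that
\[
\Nf\ll q^\eps\big(G\sqrt H+qT+qT^{1/4}\big).
\]

\subsection{Bound in Case 2}
In this case and the next, $G\ge R$ and $T\le q^{1/10}$ give
\begin{equation}\label{Phi}
\Phi\ll q^{1/5}/T.
\end{equation}
Take $\nu=4$ and $\Theta=C'+Y\sqrt{C'}$. We have $\operatorname{tr}\sE^2\le Y^2C'+\sum_iZ_i$, with the real numbers
\[
Z_i=\sum_{i'\ne i}\sum_{c\ne c'}\psi\big(r(i,c)r(i',c')\big)\,\overline\psi\big(r(i,c')r(i',c)\big).
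\]
Therefore
\begin{equation}\label{var}
(\|\sM\|^2-\Theta)_+^4\le Y\sum_iZ_i^2.
\end{equation}

For integer polynomials $\ell_0,\ell_1$ of degree at most one, let $\mathcal Z(\ell_0,\ell_1)$ be the number of solutions of
\begin{equation}\label{cong}
y_2\kappa_2\,\ell_0(c_1')\,(\ell_0+y_1\ell_1)(c_1)\equiv y_1\kappa_1\,\ell_0(c_2')\,(\ell_0+y_2\ell_1)(c_2)\pmod q
\end{equation}
with $0<|y_j|\le Y$, $|c_j|,|c_j'|\le2C$, $\kappa_j:=c_j-c_j'\ne0$ and $q\nmid\ell_0(c_j)\ell_0(c_j')$. By orthogonality, $\E_\psi Z_i^2$ counts coincidences between two ratios $r(i,c)r(i',c')/(r(i,c')r(i',c))$. Subtracting $1$ from each ratio and using \eqref{minor}, we find for every $0\le t<|d|$ that
\[
\E_\psi Z_i^2\le\mathcal Z(\ell_0,\ell_1),\qquad\text{where }\ \ell_0(c)=r(i,c+t),\quad\ell_1(c)=h\wedge(d,c+t).
\]
Let $\mathcal L_0$ be the set of integer polynomials $\xi c+\eta$ with $|\xi|\le KA$ and $|\eta|\le KR$. Define $\mathcal L_1$ in the same way, with both bounds divided by $Y$. For a large constant $K$ we have $\ell_0\in\mathcal L_0$ and $\ell_1\in\mathcal L_1$.

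For fixed $i$, the map $(d,\pi,t)\mapsto(\ell_0,\ell_1)$ has fibres of size $O(q^\eps)$. Indeed, $d$ divides the nonzero determinant of $\ell_0$ and $\ell_1$. The slope of $\ell_1$ is $h_1$, and the congruence $h_1t\equiv\ell_1(0)\pmod d$ determines $t$ because $(h_1,d)=1$. Then $\pi$ is determined. Since $|\mathcal L_0||\mathcal L_1|\asymp G^2D^2/Y^2$, it follows that
\begin{equation}\label{embed}
\sum_d|d|\,\E_dZ_i^2\ll q^\eps D^2\,\overline{\mathcal Z},
\end{equation}
where $\overline{\mathcal Z}$ is the mean of $\mathcal Z$ over $\mathcal L_0\times\mathcal L_1$. We divide the solutions of \eqref{cong} into three kinds.

\smallskip
(i) If $c_1=c_2$ and $c_1'=c_2'$, then $y_1=y_2$. These solutions contribute $O(YC^2)$ to $\overline{\mathcal Z}$.

\smallskip
(ii) Suppose that exactly one of these two equalities holds. Exchanging $c_j$ and $c_j'$ for both $j$ preserves \eqref{cong}, so we may assume $c_1'=c_2'$. The coefficient of $\ell_1(0)$ in \eqref{cong} is then $y_1y_2\ell_0(c_1')(\kappa_2-\kappa_1)\not\equiv0$. So $\ell_1(0)$ is determined by the other variables, and the contribution is $O(Y^3C^3/R)$.

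\smallskip
(iii) Suppose that $c_1\ne c_2$ and $c_1'\ne c_2'$, and fix all the $y_j,c_j,c_j'$. If two different $\ell_1$ solve \eqref{cong} with the same $\ell_0$, their difference $\ell$ satisfies
\begin{equation}\label{bil}
\kappa_2\,\ell_0(c_1')\ell(c_1)\equiv\kappa_1\,\ell_0(c_2')\ell(c_2)\pmod q.
\end{equation}
So the number of pairs $(\ell_0,\ell_1)$ is at most $|\mathcal L_0|$ plus the number of pairs of nonzero $\ell_0,\ell\in\mathcal L_0-\mathcal L_0$ satisfying \eqref{bil}.

The bilinear relation \eqref{bil} is nondegenerate. It therefore matches the classes of $\ell_0$ and $\ell$ in $\mathbb P^1(\F)$ by a permutation. Let $n(\zeta)$ be the number of nonzero polynomials of $\mathcal L_0-\mathcal L_0$ in the class $\zeta$, and let $\infty$ be the class of the constants. Then $n(\infty)\ll R$, while $n(\zeta)\ll A$ for $\zeta\ne\infty$. Since $AR=R^2/C\le q$, the divisor bound gives $\sum_{\zeta\ne\infty}n(\zeta)^2\ll q^\eps AR$. The number of pairs is thus $\ll q^\eps AR$, with an additional $O(R^2)$ if the permutation fixes $\infty$. That happens only when $\kappa_1=\kappa_2$. The contribution to $\overline{\mathcal Z}$ is
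\[
\ll\frac{Y^2}{A^2R^2}\cdot Y^2\big(q^\eps C^4AR+C^3R^2\big)\ll\frac{q^\eps Y^4C^5}{R^2}.
\]

As $Y\le C$, the bound in (ii) is at most the geometric mean of the other two. By \eqref{var} and \eqref{embed}, the estimate \eqref{master} holds with
\[
\rho=\frac1{YC^2}+\frac{Y^2C}{R^2}.
\]
By \eqref{Phi} we have $\Phi Y^2C/R^2\ll q^{-2/5}T^{-2}$. From $GC^2\ge R^2$ and $G\ge R$ we have
\[
\frac\Phi{YC^2}\ll q^{-1/2}+\frac1R+\frac{q^{6/5}}{R^3}\ll q^{-2/5}(1+T^{-2}).
\]
Finally $\Theta/(YC)\ll q^{-1/10}$. Hence $\Nf\ll q^{1+\eps}(T+T^{1/2})$.

\subsection{Bound in Case 3}
Take $\nu=4$ and $\Theta=C'$, so that
\[
(\|\sM\|^2-\Theta)_+^4\le Y^2\sum_{i\ne i'}|\sE_{ii'}|^4.
\]
Let $\ell_1=r(i,\cdot)$ and $\ell_2=r(i',\cdot)$. Split the sum over $c$ defining $\sE_{ii'}$ into $O(C/L)$ intervals $I$ of length at most $L=q^{3/10}$. The mean over $\psi$ of the fourth power of the modulus of each piece is $\sum_{\lambda\ne0}n(\lambda)^2$, where $n(\lambda)$ now counts the $c_1,c_2\in I$ with
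\[
\ell_1(c_1)\ell_1(c_2)\equiv\lambda\,\ell_2(c_1)\ell_2(c_2)\not\equiv0\pmod q.
\]
This relation is symmetric in $c_1,c_2$ and is the graph of an invertible M\"obius transformation. The coefficient of $c_1c_2$ vanishes for at most one $\lambda$, and for that value $n(\lambda)\ll L$. For the others, $n(\lambda)\ll q^\eps$ by the second part of Lemma \ref{CG}. Since $\sum n(\lambda)\ll L^2$, we get $\sum n(\lambda)^2\ll q^\eps L^2$, and so $\E_\psi|\sE_{ii'}|^4\ll q^\eps C^4/L^2$.

Thus \eqref{master} holds with $\rho=q^{-3/5}$, and \eqref{Phi} gives $\Nf\ll q^{1+\eps}(T+T^{3/4})$.

\subsection{Bound in Case 4}
Here the boxes are too thin to contain progressions in many directions, so we use horizontal ones on both sides. Write $x=v_1$ and $d=w_1$, so that $1\le|x|,|d|\le q^{1/10}$. Take $v^*=(0,-1/x)$ and $w^*=(0,-1/d)$. For a function $a$ on $\F$ put $\widetilde a(p,\psi)=(q-1)^{-1/2}\sum_ma(m)\psi(m-p)$. By \eqref{U2} and \eqref{vanish},
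\[
\mathcal B=\sum_\psi\epsilon_\psi\sum_{v,w}\overline\psi(v\wedge w)\,\widetilde a_v(x/d,\psi)\,\widetilde b_w(d/x,\psi),
\]
where $\epsilon_\psi$ is a Gauss sum divided by $\sqrt q$. The principal character contributes $\ll Rq^{-1/2}\|a\|\|b\|$, which is acceptable. From now on $\psi$ is nonprincipal, and $|\epsilon_\psi|=1$.

Extend $a_v$ and $b_w$ by zero to all $v_2,w_2\in\Z$. For fixed $x,d,\psi$ the kernel may be taken to be $\overline\psi(r)\one_{|r|\le2R}$, with $r=xw_2-dv_2$. It is a submatrix of a Toeplitz matrix, so by Lemma \ref{burgess} its norm is
\[
\ll\Theta_0:=R^{2/3}q^{1/8+\eps}.
\]
Write $v_2=\xi+sx$ and $w_2=\eta+td$, with $0\le\xi<|x|$ and $0\le\eta<|d|$. The kernel depends on $s,t$ only through $t-s$. Passing to Fourier series in $s$ and $t$ expresses the sum as an integral over $\vartheta\in[0,1]$ of forms of the same shape, with the kernel replaced by the $|x|\times|d|$ matrix
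\[
\sM_{x,d,\psi}=\bigg(\sum_{t:\ |x\eta-d\xi+txd|\le2R}\overline\psi(x\eta-d\xi+txd)\,e(t\vartheta)\bigg)_{\xi,\eta},\qquad\|\sM_{x,d,\psi}\|\ll\Theta_0.
\]
The transform applied to $a$ does not involve $d$ or $\psi$, and the one applied to $b$ does not involve $x$ or $\psi$. By Parseval's identity it suffices to bound the norm of the new form for each $\vartheta$.

If $r_1,\dots,r_4$ lie in one class modulo $xd$ and $r_1r_2\equiv r_3r_4\not\equiv0\pmod q$, then the congruence holds modulo $qxd$. By the divisor bound it has $\ll q^\eps(R/|xd|)^2(1+R^2/(q|xd|))$ solutions with $|r_j|\le2R$. Bounding the operator norm by the Hilbert--Schmidt norm, we get
\[
\sum_\psi\|\sM_{x,d,\psi}\|^4\ll q^\eps\Big(qR^2+\frac{R^4}{|xd|}\Big).
\]
The sum of this over $x$ for fixed $d$, or over $d$ for fixed $x$, is $\ll\Omega:=q^{11/5+\eps}(T+T^2)$.

Consider the triples $(x,d,\psi)$ with $\Theta<\|\sM_{x,d,\psi}\|\le2\Theta$, where $1\le\Theta\ll\Theta_0$. For fixed $d$ there are $\ll\Omega/\Theta^4$ of them. The unit vectors $(q-1)^{-1/2}\psi(\,\cdot-d/x)$ with the same $x$ are orthogonal. For different $x$ their inner products are normalized Jacobi sums, of size $O(q^{-1/2})$. We use either Bessel's inequality for each $x$, or the row sums of the Gram matrix as in the Hal\'asz--Montgomery method. For any function $b'$ on $\F$ this gives
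\[
\sum_{(x,\psi)}|\widetilde{b'}(d/x,\psi)|^2\ll\min\Big(q^{1/10},\,1+\frac{\Omega}{\Theta^4\sqrt q}\Big)\|b'\|^2.
\]
The same holds on the other side, with $x$ fixed. By Cauchy--Schwarz, these triples contribute a form of norm
\[
\ll\Theta\min\Big(q^{1/10},\,1+\frac\Omega{\Theta^4\sqrt q}\Big)\ll\Theta_0+q^{3/40}\Big(\frac\Omega{\sqrt q}\Big)^{1/4}.
\]
The triples with $\|\sM_{x,d,\psi}\|\le1$ contribute $O(q^{1/10})$ in the same way. Summing over dyadic $\Theta$ and squaring, we obtain
\[
\Nf\ll q^\eps\big(q^{59/60}T^{2/3}+qT^{1/2}+qT\big).
\]

In all four cases $\Nf\ll q^\eps(G\sqrt H+qT^{1/4}+qT^2)$. This proves Lemma \ref{key} and completes the proof of Theorem \ref{main}. \qed

\renewcommand{\refname}{REFERENCES}
\begin{thebibliography}{99}\small

\bibitem{BCL} S. Baluyot, V. Chandee and X. Li, \emph{Low-lying zeros of a large orthogonal family of automorphic $L$-functions}, arXiv:2310.07606.

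\bibitem{BP} V. Blomer and A. Pascadi, \emph{Bilinear forms with Kloosterman sums via quadratic characters}, arXiv:2607.24311.

\bibitem{CLM} V. Chandee, X. Li and M. B. Milinovich, \emph{One-level densities of large even and odd orthogonal families of automorphic $L$-functions}, arXiv:2605.17012.

\bibitem{CG} J. Cilleruelo and M. Z. Garaev, \emph{Concentration of points on two and three dimensional modular hyperbolas and applications}, Geom. Funct. Anal. 21 (2011), 892--904; arXiv:1007.1526.

\bibitem{DFS} L. Devin, D. Fiorilli and A. S\"odergren, \emph{Extending the unconditional support in an Iwaniec--Luo--Sarnak family}, arXiv:2210.15782.

\bibitem{DPR} S. Drappeau, K. Pratt and M. Radziwi\l\l, \emph{One-level density estimates for Dirichlet $L$-functions with extended support}, Algebra Number Theory 17 (2023), 805--830.

\bibitem{HP} D. R. Heath-Brown and L. B. Pierce, \emph{Burgess bounds for short mixed character sums}, J. Lond. Math. Soc. 91 (2015), 693--708; arXiv:1404.1677.

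\bibitem{HR} C. P. Hughes and Z. Rudnick, \emph{Linear statistics of low-lying zeros of $L$-functions}, Q. J. Math. 54 (2003), 309--333.

\bibitem{Iw} H. Iwaniec, \emph{Topics in classical automorphic forms}, Amer. Math. Soc., 1997.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{IL} H. Iwaniec and X. Li, \emph{The orthogonality of Hecke eigenvalues}, Compos. Math. 143 (2007), 541--565.

\bibitem{ILS} H. Iwaniec, W. Luo and P. Sarnak, \emph{Low lying zeros of families of $L$-functions}, Publ. Math. IH\'ES 91 (2000), 55--131.

\bibitem{KS} N. M. Katz and P. Sarnak, \emph{Zeroes of zeta functions and symmetry}, Bull. Amer. Math. Soc. 36 (1999), 1--26.

\bibitem{Paul} A. Paul, \emph{One-level density of zeros of $\Gamma_1(q)$ $L$-functions}, arXiv:2512.20066.

\bibitem{Sh} I. D. Shkredov, \emph{Modular hyperbolas and bilinear forms of Kloosterman sums}, arXiv:1905.00291.

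\bibitem{WF} W. K. Wootters and B. D. Fields, \emph{Optimal state-determination by mutually unbiased measurements}, Ann. Physics 191 (1989), 363--381.

\bibitem{Zhou} Z. Zhou, \emph{Nonvanishing of the family of $\Gamma_1(q)$-automorphic $L$-functions at $s=1/2$}, arXiv:2612.47831.

\end{thebibliography}
\end{document}
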